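\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bd}{\mathbf d}
\newcommand{\bL}{\mathbf L}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bw}{\mathbf w}

\title[Trace formula for dispersing billiards]{Trace formula for dispersing billiard flows:\\ all closed trajectories and all times}
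\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Atiyah--Bott--Guillemin trace formula for the billiard flow on a compact manifold of any dimension with concave boundary, assuming negative curvature, or nonpositive curvature and finite horizon. Closed trajectories may graze the boundary any number of times. Each carries an explicit weight, which for two grazing points already depends on the regularization. The remainder is uniform in time. As a consequence, the dynamical determinant of a planar Sinai billiard flow with finite horizon continues holomorphically past its line of convergence.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves a trace formula for dispersing billiards that holds in every dimension, puts no condition on the closed trajectories, and is uniform in time.

The model is the geodesic flow $\varphi^t$ of a closed negatively curved manifold. For suitable mollifiers $E_\eps$, the Atiyah--Bott--Guillemin formula \cite{AB67,G77} reads
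\[
\lim_{\eps\to0}\tr E_\eps(\varphi^t)^*E_\eps=\sum_\gamma\frac{T_\gamma^\#\,\delta(t-T_\gamma)}{|\det(I-\cP_\gamma)|}\qquad\text{in }\mathcal D'((0,\infty)).
\]
Here $\gamma$ runs over closed trajectories, iterates included, with period $T_\gamma$, primitive period $T^\#_\gamma$ and linearized Poincar\'e map $\cP_\gamma$. The Laplace transform of this identity underlies the continuation of dynamical zeta functions in \cite{GLP13,DZ16}.

For billiards the obstacle is the grazing trajectories, along which the flow is not differentiable. Chaubet--Petkov \cite{CP22} and Delarue--Sch\"utte--Weich \cite{DSW24} treat open billiards whose trapped trajectories do not graze. For closed billiards, Burago--Ferleger--Kononenko \cite{BFK98} bound the number of closed trajectories. Baladi--Demers--Liverani \cite{BDL18} prove exponential mixing of planar Sinai billiard flows, and list zeta functions among the open problems. The only trace formula for closed billiards known to us is due to Kangabire \cite{K26}. It concerns surfaces and compactly supported test functions, and it requires every closed trajectory with period in the support to graze exactly once. Such a trajectory contributes half of the usual term. The case of several grazing points is left open in \cite[\S6]{K26}.

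Let $(\Sigma,g)$ be a smooth compact manifold of dimension $n\ge2$ with strictly concave boundary and inward unit normal $\nu$, contained in a closed manifold $\widetilde\Sigma$. Let $\varphi^t$ be the billiard flow on $M=S\Sigma$ and $X$ the geodesic vector field. We use the mollifiers $E_\eps$ of \cite{K26}, which depend on an auxiliary Riemannian metric $h$ on $S\widetilde\Sigma$ (see \S\ref{s:trace}), and write
\[
\Tr_\eps(t)=\tr E_\eps(\varphi^t)^*E_\eps .
\]

Let $x$ be an interior point of a closed trajectory $\gamma$, and let $t_1<\dots<t_m$ be the times in $(0,T_\gamma)$ at which $\varphi^tx$ grazes. If the grazing points are ignored, each $w\in\cN_x:=T_xM/\R X$ determines a Jacobi field $J_w$ along $\gamma$. This gives a linearized Poincar\'e map $\cP_x$ on $\cN_x$, whose conjugacy class we denote by $\cP_\gamma$. The perturbations that miss the boundary at all the grazing points form the cone
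\[
\cC_x=\{w\in\cN_x:\ \langle J_w(t_j),\nu\rangle>0\text{ for }1\le j\le m\}.
\]
Let $\omega_\gamma(x)$ be the proportion of the $h$-unit sphere of $T_xM$ that projects into $(\cP_x-I)\cC_x$, and put
\[
\omega_\gamma=\frac1{T^\#_\gamma}\int_0^{T_\gamma^\#}\omega_\gamma(\varphi^sx)\,ds,\qquad
\mu=\sum_\gamma\frac{\omega_\gamma T_\gamma^\#\,\delta(t-T_\gamma)}{|\det(I-\cP_\gamma)|}.
\]
When $I-\cP_\gamma$ is invertible, $\omega_\gamma=1$ for $m=0$ and $\omega_\gamma=\frac12$ for $m=1$. We write $\mu_0$ for the part of $\mu$ with $m=0$. Our assumption on the sectional curvature $K$ is
\begin{equation}\label{H}
\begin{gathered}
K\le0\text{ in a neighbourhood of }\Sigma,\text{ and}\\
\text{either $K<0$ on $\Sigma$, or $\Sigma$ contains no complete geodesic of $\widetilde\Sigma$.}
\end{gathered}
\end{equation}
The second alternative is the finite horizon condition.

\begin{theo}\label{t:main}
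Assume \eqref{H}. For every continuous $f$ on $[0,\infty)$ which vanishes near $0$ and satisfies $\sum_{k}\sup_{[k,k+1]}|f|<\infty$,
\begin{equation}\label{e:main}
\lim_{\eps\to0}\int_0^\infty f(t)\Tr_\eps(t)\,dt=\sum_\gamma\frac{\omega_\gamma T_\gamma^\#f(T_\gamma)}{|\det(I-\cP_\gamma)|}.
\end{equation}
Moreover, there are $C,\beta,\eps_0>0$ such that for all $0<\eps\le\eps_0$, $T\ge1$ and $f\in C^1(\R)$ supported in $[T,T+1]$,
\begin{equation}\label{e:uniform}
\Big|\int f(t)\Tr_\eps(t)\,dt-\int f\,d\mu\Big|\le C\|f\|_{C^1}\big(\eps^\beta+e^{-\beta T}\big).
\end{equation}
Also $\mu([T,T+1])\le C$ and $(\mu-\mu_0)([T,T+1])\le Ce^{-\beta T}$.
\end{theo}

Thus $f$ may equal $e^{-\lambda t}$ for large $t$, for any $\operatorname{Re}\lambda>0$. The decay condition is sharp in the sense that both sides of \eqref{e:main} are infinite if $f(t)=1/t$ for large $t$ (Remark \ref{r:sharp}). The weight cannot be replaced by a constant depending on $m$: for $m=2$ it takes every value in $(0,\frac12)$ as $h$ varies (Proposition \ref{p:weight}).

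On bounded time intervals no curvature assumption is needed. It is replaced by a condition on the linearized flow, given in Definition \ref{d:nondeg}.

\begin{theo}\label{t:local}
Let $\mathcal I\subset(0,\infty)$ be compact, and suppose that the closed trajectories with period in $\mathcal I$ are non-degenerate. Then there are finitely many of them, and for $f\in C^1(\R)$ supported in $\mathcal I$,
\[
\int f(t)\Tr_\eps(t)\,dt=\int f\,d\mu+O_{\mathcal I}\big(\eps^{1/2}\|f\|_{C^1}\big).
\]
\end{theo}

By Lemma \ref{l:curv}, this contains the main theorem of \cite{K26}. The uniform estimate \eqref{e:uniform} lets us go further and continue the dynamical determinant
\[
\zeta_0(\lambda)=\exp\Big(-\sum_\gamma\frac{\omega_\gamma T_\gamma^\#e^{-\lambda T_\gamma}}{T_\gamma|\det(I-\cP_\gamma)|}\Big),\qquad\operatorname{Re}\lambda>0 .
\]
Let $\mathfrak m$ be the Liouville probability measure. We say that the flow \emph{mixes exponentially} if there are $C,c>0$ such that, for all Lipschitz $F_1,F_2$ on $M$ and $t\geq 0$,
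\begin{equation}\label{e:mix}
\Big|\int(F_1\circ\varphi^t)F_2\,d\mathfrak m-\int F_1\,d\mathfrak m\int F_2\,d\mathfrak m\Big|\le Ce^{-ct}\|F_1\|_{\rm Lip}\|F_2\|_{\rm Lip}.
\end{equation}
A \emph{planar Sinai billiard} is the complement in $\R^2/\mathbb Z^2$ of finitely many convex scatterers with disjoint closures and smooth, positively curved boundaries. If it has finite horizon, then \eqref{e:mix} holds by \cite[Corollary 1.3]{BDL18}.

\begin{theo}\label{t:zeta}
Assume \eqref{H} and \eqref{e:mix}; for instance, let $\Sigma$ be a planar Sinai billiard containing no complete straight line. Then for some $\delta>0$ the function $\zeta_0$ extends holomorphically to $\operatorname{Re}\lambda>-\delta$, where its only zero is a simple zero at $\lambda=0$. For some constant $c_0$,
\[
\sum_{T_\gamma\le T}\frac{\omega_\gamma T_\gamma^\#}{|\det(I-\cP_\gamma)|}=T+c_0+O(e^{-\delta T}).
\]
Both statements remain true if the grazing trajectories are omitted from the sums.
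\end{theo}

The last display is the sum rule of Hannay and Ozorio de Almeida \cite{HO84}, with an exponential remainder. The idea of deducing such asymptotics from mixing is due to Margulis \cite{M69}. We do not continue $\zeta_0$ beyond this half-plane, and for tables other than planar Sinai billiards \eqref{e:mix} is a hypothesis.

As in \cite{K26}, the trajectories that are reflected near a grazing point of $\gamma$ do not contribute in the limit. Our reason is that they can close up to within $\eps$ only if these reflections have angle $O(\eps)$, which confines them to slabs of width $O(\eps^2)$. This avoids the injectivity problem of \cite[\S6]{K26}.

For long times we bound a sum of inverse Jacobians over all types of trajectories (Proposition \ref{p:count}). For planar tables, similar sums are controlled by the growth lemmas of Baladi--Demers \cite{BD22}. In higher dimensions the growth lemma of B\'alint--T\'oth \cite{BT08} needs a complexity hypothesis, which can fail \cite{BT12}. We need no such hypothesis. Instead we compare the billiard with a volume preserving flow for which the boundary is transparent at small angles.

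\medskip\noindent\textbf{Organization of the paper.}
\S\ref{s:setup} fixes notation and \S\ref{s:glancing} linearizes the flow along a grazing trajectory. \S\ref{s:nondeg} introduces non-degeneracy, and \S\ref{s:long} contains the estimates for long trajectories. The three theorems are proved in \S\ref{s:trace}. The weights are studied in \S\ref{s:weights}.

\section{Setup}\label{s:setup}

Write $\Sigma=\{b\ge0\}\subset\widetilde\Sigma$, where $\nu=\nabla b$ has length one on $\partial\Sigma=\{b=0\}$. Strict concavity means that $\nabla^2b$ is positive definite on $T\partial\Sigma$. We regard $b$ as a function on $\widetilde M=S\widetilde\Sigma$, so that $Xb(p,v)=\langle v,\nu\rangle$ and $X^2b(p,v)=\nabla^2b(v,v)$. The distances of $h$ and $g$ are denoted by $d$ and $d_g$. Positive constants $c,C$ may change from line to line.

When a trajectory meets the boundary, we call $\theta=|Xb|$ the \emph{angle}. If $\theta>0$, the contact is a \emph{reflection} and $v$ is replaced by $v+2\theta\nu$. If $\theta=0$, it is a \emph{grazing} (or glancing) point.

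Near each point of $M$, one of $b>0$, $Xb\neq0$, $X^2b>0$ holds. By Taylor's formula and compactness there is $s_0\in(0,\frac1{10})$, less than a quarter of the injectivity radius, such that
\begin{equation}\label{e:escape}
b(e^{sX}x)\ge\tfrac12b(x)-2s\max(0,-Xb(x))+cs^2,\qquad x\in M,\quad 0\le s\le s_0 .
\end{equation}
The same holds with $-X$ in place of $X$. In particular, contacts with the boundary are at least $s_0$ apart in time.

A \emph{section} is a small open set $S$ of unit vectors based on, and transversal to, a hypersurface $H\Subset\Sigma^\circ$. Canonical coordinates on $T^*H$ identify $S$ with a ball centred at $0$ in $\R^N$, where $N=2n-2$. Let $\pi:\R^N\to\R^{n-1}$ be the projection to the base coordinates. We take $S$ so small that $(s,z)\mapsto e^{sX}z$ is a chart near $[-2s_0,2s_0]\times\overline S$. In this chart the Liouville volume is $ds\,dz$, so Poincar\'e maps preserve $dz$.

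A trajectory segment $\sigma$ with ends on sections has an initial point $z_\sigma$, a final point $\bar z_\sigma$ and a length $T_\sigma$. If both ends lie on $S$, we call $\sigma$ a \emph{return} to $S$ and set $u_\sigma=\bar z_\sigma-z_\sigma$.

We localize as follows. Given $\bar x\in M$ and a sign with $\pm Xb(\bar x)\ge0$, let $S$ be a section centred at $e^{\pm s_0X}\bar x$. If $\bar x\in M^\circ$, let $\Omega=M$. If $\bar x\in\partial M$, let $\Omega$ be $M\cap\{Xb\ge0\}$ or $M\cap\{Xb<0\}$, according to the sign. Let $\rho=\tilde\rho\,1_\Omega$, where $\tilde\rho\ge0$ is smooth and supported sufficiently close to $\bar x$. We call $(S,\rho)$ a \emph{patch}. By \eqref{e:escape}, each $x\in M^\circ$ with $\rho(x)\ne0$ is joined to $S$ by an orbit segment of $X$ in $M^\circ$ of length at most $2s_0$. Using both signs at glancing points, we can write $1_M$ as a finite sum of such functions $\rho$, with supports as small as we wish.

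\section{Billiard flow and glancing points}\label{s:glancing}

For $x=(p,v)$ we identify $\cN_x$ with the pairs $(J,J')\in v^\perp\times v^\perp$, and also with the tangent space of any hypersurface through $x$ transversal to $X$. A \emph{Jacobi field} is obtained by transporting such a pair by the differentials of the geodesic flow and of the reflections. We use the classical quadratic form $Q=\langle J,J'\rangle$; see for example \cite{LW95}. Between reflections,
\begin{equation}\label{e:Q1}
(|J|^2)'=2Q,\qquad Q'=|J'|^2-K(J,v)|J|^2 .
\end{equation}
At a reflection of angle $\theta$, let $\hat J\in T\partial\Sigma$ be the variation of the reflection point. On both sides, $J$ is the projection of $\hat J$ to $v^\perp$ and $Q=\langle\hat J,J'\rangle$. So $|J|$ is continuous, and differentiating the reflection law gives
\begin{equation}\label{e:Q2}
Q^+-Q^-=2\theta\,\nabla^2b(\hat J,\hat J).
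\end{equation}

Consider a trajectory of length $T$ from the centre of a section $S$ to the centre of a section $\bar S$, with grazing times $t_1<\dots<t_m$. For $w\in\R^N$ and $a\in\R^m$, let $J_{w,a}$ have initial value $w$ and be a Jacobi field, except that $J'$ jumps by $a_j\nu$ at $t_j$. Let $\cL(w,a)\in\R^N$ be its final value, and put
\[
\ell_j(w,a)=\langle J_{w,a}(t_j),\nu\rangle .
\]
These maps are linear, $\ell_j$ does not depend on $a_j,\dots,a_m$, and $\ell_j(\cdot,0)\ne0$.

\begin{lemm}\label{l:lin}
For $z\in S$ near $0$, the trajectory of $z$ reaches $\bar S$ at a point $P(z)$ and a time $T(z)$. Let $a_j(z)$ be twice the angle of its reflection near $t_j$, or $0$ if there is none. Then $(P(z),T(z),a(z))\to(0,T,0)$ as $z\to0$. With $a=a(z)$ and $r=|z|+|a|$,
\begin{equation}\label{e:lin}
P(z)=\cL(z,a)+O(r^2),\qquad \ell_j(z,a)\ge-Cr^2,\qquad a_j>0\ \Rightarrow\ |\ell_j(z,a)|\le Cr^2 .
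\end{equation}
If $\ell_j(z,0)>C|z|^2$ for all $j$, then $a=0$ and $T(z)=T+O(|z|)$.
\end{lemm}

\begin{proof}
Near the $j$th grazing point, $\Gamma_j=\{Xb=0\}\subset\widetilde M$ is transversal to $X$, because $X^2b>0$. Use coordinates on $\Gamma_j$ centred at that point. The maps $S\to\Gamma_1\to\dots\to\Gamma_m\to\bar S$ given by the geodesic flow of $\widetilde\Sigma$ and the transversal reflections are smooth, and their differentials are given by Jacobi fields.

Let the incoming geodesic cross $\Gamma_j$ at $\zeta=(J,J')$. Along this geodesic $b$ has a non-degenerate minimum, equal to $b(\zeta)=\langle J,\nu\rangle+O(|\zeta|^2)$. If $b(\zeta)\ge0$, there is no reflection. If $b(\zeta)<0$, there is one, at $e^{-sX}\zeta$ with $s\asymp a_j\asymp|b(\zeta)|^{1/2}$. It adds $a_j\nu$ to the velocity, at a point within $O(|\zeta|+a_j)$ of the grazing point. The projection to $\Gamma_j$ along $X$ is smooth, so the outgoing geodesic crosses $\Gamma_j$ at
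\[
\zeta+a_j(0,\nu)+O(|\zeta|^2+a_j^2).
\]
Induction on $j$ gives the convergence and \eqref{e:lin}. If $j$ is the first index with $a_j>0$, then $\ell_j(z,0)+O(|z|^2)=b(\zeta)<0$. This gives the last assertion.
\end{proof}

By the lemma, $\varphi^tx$ is continuous in $(t,x)$ wherever $x,\varphi^tx\in M^\circ$. Since the speed is one, its base point is continuous on $(0,\infty)\times M^\circ$. Hence a limit of returns of bounded length, with ends in a compact part of $S$, is a return.

\section{Non-degeneracy assumption}\label{s:nondeg}

For a closed trajectory $\gamma$ we use the notation of \S\ref{s:glancing} with $\bar S=S$ and $T=T_\gamma$, so that $\cP_\gamma=\cL(\cdot,0)$.

\begin{defi}\label{d:nondeg}
The closed trajectory $\gamma$ is \emph{non-degenerate} if
\begin{enumerate}
\item[(i)] $\det(I-\cP_\gamma)\ne0$, and
\item[(ii)] $(w,a)=0$ is the only solution of
\[
\cL(w,a)=w,\qquad a_j\ge0,\quad\ell_j(w,a)\ge0,\quad a_j\ell_j(w,a)=0\qquad(1\le j\le m).
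\]
\end{enumerate}
\end{defi}

Both conditions concern periodic fields $J_{w,a}$, so they do not depend on $S$. For $m=0$ they coincide. Remark \ref{r:nec} shows why (ii) is needed.

\begin{lemm}\label{l:close}
If $\gamma$ is non-degenerate, then $|z|+|a(z)|\le C|P(z)-z|$ for $z$ near $0$.
\end{lemm}

\begin{proof}
Otherwise there are $z_k\to0$ with $P(z_k)-z_k=o(r_k)$, where $r_k=|z_k|+|a(z_k)|\to0$. By \eqref{e:lin}, any limit point of $(z_k,a(z_k))/r_k$ is a nonzero solution of (ii).
\end{proof}

\begin{lemm}\label{l:curv}
Suppose that $K\le0$ along $\gamma$, and that $\gamma$ has a reflection or passes through a point where $K<0$. Then $\gamma$ is non-degenerate. In particular, under \eqref{H} every closed trajectory is non-degenerate.
\end{lemm}

\begin{proof}
Let $\cL(w,a)=w$ and $a_j\ell_j(w,a)=0$ for all $j$, and put $J=J_{w,a}$. Then $Q$ does not jump at the grazing times. By \eqref{e:Q1} and \eqref{e:Q2} it is nondecreasing, and being periodic it is constant. So $J'=0$, $a=0$ and $|J|$ is constant. Also $J$ vanishes at every reflection and wherever $K<0$. Hence $w=0$. This proves (ii), and the case $a=0$ proves (i).
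\end{proof}

\section{Long trajectories}\label{s:long}

In this section we assume \eqref{H}, and no constant depends on the lengths of the trajectories. There are $T_0\ge1$ and $\theta_0>0$ such that either $K<0$ on $\Sigma$, or every segment of length $T_0$ has a reflection of angle at least $\theta_0$. Indeed, segments defined on $[-k,k]$ with all angles below $1/k$ would subconverge to a complete geodesic in $\Sigma$.

Fix patches $(S_i,\rho_i)$ with $\sum\rho_i=1_M$, and closed balls $S_i'\subset S_i$ whose interiors contain the projections of $\supp\rho_i$. We treat the sections as disjoint, by labelling their points. Every trajectory meets $\bigcup S_i'$ in every time interval of length one. An \emph{arc} is a segment of length greater than $T_0$, without grazing points, with both ends in $\bigcup S'_i$. Every arc can be cut into arcs of length at most $T_1=2T_0+2$.

\subsection{Classes of arcs}

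The reflections divide a broken geodesic into \emph{flights}. For segments of length greater than $T_0$ with ends on the sections, all flights have length at least some $s_1\in(0,s_0]$. If two broken geodesics have the same number of flights, we match corresponding flights affinely, and let $\bd$ be the largest $d_g$-distance between matched points. Otherwise we put $\bd=\infty$. The triangle inequality holds for $\bd$.

For $x=(p,v)$ and $x'=(p',v')$ with $p,p'$ close, put
\[
\bQ(x,x')=-\langle\exp_p^{-1}p',v\rangle-\langle\exp_{p'}^{-1}p,v'\rangle=\langle\exp_p^{-1}p',\Pi v'-v\rangle,
\]
where $\Pi$ is parallel transport. On a section, $\bQ(z,z+w)$ is a quadratic form in $w$ whose coefficients are smooth in $(z,w)$. At $w=0$ these are the coefficients of the form $Q_z$ of \S\ref{s:glancing}. The next lemma is a quantitative version of the convexity of distance used in \cite{BFK98}.

\begin{lemm}\label{l:mono}
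There are $r_0,c>0$ with the following property. If $\sigma,\sigma'$ are segments from $S_i$ to $S_j$, of length greater than $T_0$, with $\bd=\bd(\sigma,\sigma')\le r_0$, then
\[
\cE:=\bQ(\bar z_\sigma,\bar z_{\sigma'})-\bQ(z_\sigma,z_{\sigma'})\ge c\big(|z_\sigma-z_{\sigma'}|^2+|\bar z_\sigma-\bar z_{\sigma'}|^2+\bd^4\big).
\]
The lengths of corresponding flights differ by at most $2\bd$.
\end{lemm}

\begin{proof}
Take $r_0\le s_1/4$ small. Let $p(s),p'(t)$ be the base points of $\sigma,\sigma'$, and put
\[
D=\tfrac12d_g(p(s),p'(t))^2,\qquad v=\dot p(s),\qquad\xi=\exp^{-1}_{p(s)}p'(t),\qquad v_1=\partial_t\xi .
\]
Let $\xi^\perp$ be the component of $\xi$ orthogonal to $v$. Then
\[
D_s=-\langle\xi,v\rangle,\quad D_{st}=-\langle v_1,v\rangle,\quad|\xi^\perp|^2=2D-D_s^2,\quad\bQ=D_s+D_t .
\]
The Rauch and Hessian comparison theorems give $|v_1|\le1$ and $D_{ss},D_{tt}\ge1$. If $K<0$, they give $D_{ss}\ge1+c|\xi^\perp|^2$.

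\smallskip\noindent\textbf{Step 1:} Convexity.
Parametrize two corresponding flights, of lengths $l$ and $l'$, by $[0,1]$. The second derivative of $D$ is at least $(l-l')^2$, and $0\le D\le\bd^2/2$. So $D$ is largest at an end, and $|l-l'|\le2\bd$. In particular $\frac12\le ds/dt\le2$ along the matching.

\smallskip\noindent\textbf{Step 2:} Monotonicity.
Since $1-\langle v,v_1\rangle\ge\frac12|v-v_1|^2$, along the matching we have
\begin{equation}\label{e:dQ}
d\bQ\ge(D_{ss}-1)\,ds+\tfrac12|v-v_1|^2(ds+dt).
\end{equation}
At a matched pair of reflections $b(p)=b(p')=0$, so Taylor's formula and concavity give $-\langle\xi,\nu\rangle\ge c|\xi|^2$. If the angles are $\theta$ and $\theta'$, then $D_s$ jumps by at least $c\theta|\xi|^2$, and by symmetry $D_t$ jumps by at least $c\theta'|\xi|^2$. Thus $d\bQ$ is a nonnegative measure of total mass $\cE\le4r_0$.

\smallskip\noindent\textbf{Step 3:} $|\xi^\perp|^2\le C\cE$ everywhere.
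We have $\partial_s|\xi^\perp|^2=2D_s(1-D_{ss})$, $\partial_t|\xi^\perp|^2=2\langle\xi^\perp,v_1-v\rangle$ and $|D_s|\le r_0$. Therefore, jumps included,
\[
\big|d|\xi^\perp|^2\big|\le2r_0\,d\bQ+2|\xi^\perp|\,|v-v_1|\,dt .
\]
On an interval where $t$ increases by $T_0$, \eqref{e:dQ} and the Cauchy--Schwarz inequality give
\[
\sup|\xi^\perp|^2\le\inf|\xi^\perp|^2+2r_0\cE+2\sqrt{2T_0\cE}\,\sup|\xi^\perp| .
\]
The infimum is at most $C\cE$. This follows from \eqref{e:dQ} if $K<0$, and otherwise from the jump at a reflection with $\theta'\ge\theta_0$. The claim follows.

\smallskip\noindent\textbf{Step 4:} Ends of flights.
Within time $s_1$ of either end of a flight, \eqref{e:dQ} provides matched points with $|v-v_1|^2\le C\cE$. In normal coordinates at $p(s)$, the vector $\sigma'(t)$ is $(\xi,v_1)$, so it is $C\sqrt\cE$-close to $e^{\langle\xi,v\rangle X}\sigma(s)$. Flowing to the end of the flight, we find that the end vectors $x,x'$ satisfy
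\[
d(e^{\tau X}x,x')\le C\sqrt{\cE}\qquad\text{for some }|\tau|\le3r_0 .
\]
If $x,x'$ lie on a section, this gives $d(x,x')\le C\sqrt\cE$. Suppose they are outgoing vectors at a reflection. By symmetry we may take $\tau\ge0$, and then \eqref{e:escape} gives $c\tau^2\le b(e^{\tau X}x)\le C\sqrt\cE$. So $d(x,x')\le C\cE^{1/4}$, and Step 1 gives $\bd\le C\cE^{1/4}$.
\end{proof}

Partition $\bigcup S_i'$ into finitely many \emph{cells}. Two arcs are \emph{equivalent} if they have the same initial cell, the same final cell, and $\bd\le r_0$. By Lemma \ref{l:mono}, we can fix the cells so small that equivalent arcs satisfy $\bd\le r_0/10$. Then this is an equivalence relation. It has three further properties.
\begin{enumerate}
\item[(E1)] \emph{Arcs of bounded length fall into finitely many classes.} Indeed, the initial vectors and lengths of their flights range over a compact set, on which $\bd$ is continuous.
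\item[(E2)] \emph{The class of a concatenation $\sigma_0\sigma_1$ is determined by the classes of $\sigma_0$ and $\sigma_1$.} Indeed, on the flight containing the junction, the affine matching and the two-piece affine matching both shift time by at most $2r_0/5$. So $\bd\le r_0/10+4r_0/5$.
\item[(E3)] \emph{There is $u_0>0$ such that two arcs which are returns to one section, with $\bd\le r_0$, $u_\sigma=u_{\sigma'}$ and $|u_\sigma|\le u_0$, are equal.} Indeed, in this case $\cE\le Cu_0|z_\sigma-z_{\sigma'}|^2$.
\end{enumerate}

\subsection{Jacobians}

The Poincar\'e map along an arc $\sigma$ is smooth near $z_\sigma$. Let $\cP_\sigma$ be its differential. Applying Lemma \ref{l:mono} with $\sigma'\to\sigma$ gives
\begin{equation}\label{e:linmono}
Q_{\bar z_\sigma}(\cP_\sigma w)-Q_{z_\sigma}(w)\ge c\big(|w|^2+|\cP_\sigma w|^2\big).
\end{equation}
Put $\Lambda(\sigma)=\det(I+\cP_\sigma^{\mathsf T}\cP_\sigma)^{1/2}\ge\max(1,\|\cP_\sigma\|)$. This is the Hilbert--Schmidt norm of $\cP_\sigma$ on the exterior algebra, so it is submultiplicative.

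A \emph{chain} $\sigma=(\sigma_0,\dots,\sigma_{q-1})$ is a sequence of arcs such that $\bar z_{\sigma_{i-1}}$ and $z_{\sigma_i}$ lie on one section, and each \emph{jump} $\bar z_{\sigma_{i-1}}-z_{\sigma_i}$ has norm at most $u_0$. We put $\cP_\sigma=\cP_{\sigma_{q-1}}\cdots\cP_{\sigma_0}$. We use two boundary operators with values in $\R^N$:
\[
B_{\rm o}(w,\bar w)=(\pi w,\pi\bar w),\qquad B_{\rm c}(w,\bar w)=\bar w-w .
\]
The second is used only if the two ends of the chain lie on one section, at distance at most $u_0$. For either choice of $B$, and $\bw=(w_0,\dots,w_q)$, define
\[
\bL\bw=\big((w_{i+1}-\cP_{\sigma_i}w_i)_{0\le i<q},\ B(w_0,w_q)\big).
\]
Eliminating $w_1,\dots,w_q$ shows that
\[
|\det\bL|=D_B(\sigma):=|\det(w\mapsto B(w,\cP_\sigma w))| .
\]

\begin{lemm}\label{l:jac}
If $u_0$ is small enough, then, with $c$ independent of $q$,
\begin{equation}\label{e:L}
\|\bL\bw\|^2\ge c\Big(|w_q|^2+\sum_{i<q}\big(|w_i|^2+|\cP_{\sigma_i}w_i|^2\big)\Big).
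\end{equation}
Moreover, for arcs:
\begin{enumerate}
\item[(a)] $\Lambda(\sigma_0\sigma_1)\ge c\Lambda(\sigma_0)\Lambda(\sigma_1)$;
\item[(b)] $|\det(I-\cP_\sigma)|\ge c\Lambda(\sigma)$ if $\sigma$ is a return with $|u_\sigma|\le u_0$;
\item[(c)] $\Lambda(\sigma)\ge c\,\theta^{-1/2}$ if $\sigma$ has a reflection of angle $\theta$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $R^2$ be the bracket in \eqref{e:L}. Let $Q_i,\bar Q_i$ be the forms at the two ends of $\sigma_i$, and $Q_q=\bar Q_{q-1}$. Summing \eqref{e:linmono} gives
\begin{align*}
c(R^2-|w_q|^2)&\le\sum_{i<q}\big(\bar Q_i(\cP_{\sigma_i}w_i)-Q_{i+1}(w_{i+1})\big)+Q_q(w_q)-Q_0(w_0)\\
&\le CR\|\bL\bw\|+Cu_0R^2 .
\end{align*}
For $B_{\rm o}$ we used that $|Q_z(w)|\le C|\pi w||w|$. Since $|w_q|\le|\cP_{\sigma_{q-1}}w_{q-1}|+\|\bL\bw\|$, we obtain \eqref{e:L}.

Taking determinants in \eqref{e:L} with $q=2$ and $B=B_{\rm o}$ gives (a), because $D_{B_{\rm o}}\le\Lambda$. The case $q=1$, $B=B_{\rm c}$ gives (b).

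For (c) we may assume $\theta\le\frac12$. Jacobi fields with $J'(0)=0$ have $Q\ge0$, so $|J|$ is nondecreasing along them. Hence one of them, with $|J(0)|\le1$, equals the projection of $\nu$ to $v^\perp$ just before the reflection. For this field $|\hat J|^2=\theta^{-2}-1$. By \eqref{e:Q2} the final value of $Q$ is at least $c/\theta$, so $\|\cP_\sigma\|^2\ge c/\theta$.
\end{proof}

\subsection{A boundary that is transparent at small angles}

For $0<\theta\le1$, a \emph{$\theta$-trajectory} is a broken geodesic in $\widetilde\Sigma$ which is reflected when it meets $\partial\Sigma$, from either side, at an angle greater than $\theta$, and goes straight on otherwise. These trajectories define a reversible flow preserving the Liouville volume. The $0$-trajectories are the billiard trajectories. Put
\[
\Delta_\theta=|b|+\big||Xb|-\theta\big| .
\]
We claim that
\begin{equation}\label{e:clear}
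\Delta_\theta\ge c\theta^2\quad\text{on every arc whose angles are all at least }2\theta .
\end{equation}
Indeed, from a point with $\Delta_\theta<c\theta^2$, follow the arc in the direction in which $b$ decreases. If $c$ is small, it meets the boundary within time $2c\theta$, at an angle in $[\theta/2,3\theta/2]$.

A \emph{pair} is a chain of two arcs. We parametrize an arc or a pair by length, $t\in[0,T]$, and write $\langle t\rangle=\min(t,T-t)$. For $0<\kappa\le1$, we call it \emph{$(\theta,\kappa)$-good} if all its angles exceed $\theta$ and
\[
\Delta_\theta(\sigma(t))\ge\kappa e^{-\alpha\langle t\rangle}\qquad(0\le t\le T).
\]
The constant $\alpha$ is fixed in the next lemma, which is a shadowing lemma of the kind used in Pesin theory \cite{KS86}.

\begin{lemm}\label{l:cont}
There are $\alpha>0$ and $A,C_1\ge1$ with the following property. Let $\sigma$ be a $(\theta,\kappa)$-good arc or pair, $B$ a boundary operator, and $y\in\R^N$ with $\eta:=C_1\kappa^{-A}|y|\le1$. Then there is a $\theta$-trajectory $\sigma^y$ between the same sections (for a pair, two of them with the same jump as $\sigma$), whose ends are displaced from those of $\sigma$ by $w,\bar w$ with $B(w,\bar w)=y$. Moreover:
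\begin{enumerate}
\item[(a)] $|w|$, $|\bar w|$, and for each piece the change of length and the distance $\bd$, are at most $\eta$;
\item[(b)] each $\sigma(t)$ lies within distance $e^{-\alpha\langle t\rangle}$ of $\sigma^y$ in $\widetilde M$;
\item[(c)] the map $y\mapsto w$ is smooth and injective, with Jacobian $D_B(\sigma^y)^{-1}$, and
\[
e^{-\eta}\le D_B(\sigma^y)/D_B(\sigma)\le e^{\eta}.
\]
\end{enumerate}
If $\theta=0$, then $\sigma^y$ has no grazing points.
\end{lemm}

\begin{proof}
Cut $\sigma$ into a chain $(\sigma_0,\dots,\sigma_{q-1})$ of arcs of length at most $T_1$, and let $k_i=\min(i,q-i)$. On $\sigma_i$ we have $\Delta_\theta\ge\kappa_i:=\kappa e^{-\alpha T_1(k_i+1)}$.

\smallskip\noindent\textbf{Step 1:} Perturbing one short arc.
The angles of $\sigma_i$ are at least $\theta+\kappa_i$. By the implicit function theorem, each hitting time is smooth on a ball of radius $c\kappa_i^2$, with first and second derivatives $O(\kappa_i^{-3})$. The number of reflections is bounded. So there is $H_i=C\kappa_i^{-A}$, with $C,A$ independent of $\alpha$, such that the following holds for $|w|\le H_i^{-1}$. There is a broken geodesic from $z_{\sigma_i}+w$ to a point $\bar z_{\sigma_i}+\Psi_i(w)$ which obeys the reflection law near the reflections of $\sigma_i$. We have $\|\Psi_i\|_{C^2}\le H_i$. Its flight lengths and its points in $\widetilde M$ differ from the matched ones of $\sigma_i$ by at most $\min(H_i|w|,\delta)$. Here $\delta=c_1\kappa_i^2$, with a constant $c_1$ as small as we wish.

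This curve is a $\theta$-trajectory. Its reflections have angle greater than $\theta$. Suppose it meets the boundary at another point $x'$, and let $x$ be the matched point of $\sigma_i$. Within time $c\kappa_i$ of a reflection $b$ is strictly monotone, so $x'$ and $x$ are at least $\sqrt\delta$ away from the ends of their flights. Now $b(x)\le C\delta$ and $b(e^{\pm\sqrt\delta X}x)\ge0$, which gives $|Xb(x)|\le C\sqrt\delta$. For small $c_1$, the numbers $b(x)$, $|Xb(x)|$, $|Xb(x')|$ are therefore at most $\kappa_i/4$. Then $\Delta_\theta(x)\ge\kappa_i$ forces $\theta\ge3\kappa_i/4>|Xb(x')|$, as required. For $\theta=0$ this shows that no such $x'$ exists.

\smallskip\noindent\textbf{Step 2:} Joining the arcs.
We solve $F(\bw)=(0,y)$, where
\[
F(\bw)=\big((w_{i+1}-\Psi_i(w_i))_{i<q},\ B(w_0,w_q)\big),\qquad dF(0)=\bL .
\]
Give $w_i$ and the $i$th component of $F$ the weight $e^{\beta_0k_i}$, for $0\le i\le q$. Conjugating by these weights changes $\bL$ by an operator of norm at most $e^{\beta_0}-1$; this is the Combes--Thomas argument. By \eqref{e:L} we can fix $\beta_0>0$ so that $\|\bL^{-1}\|\le C_2$ in the weighted $\ell^2$ norm. Put $\alpha=\beta_0/(2AT_1)$. On the weighted ball of radius $2C_2|y|$,
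\begin{equation}\label{e:decay}
H_i|w_i|\le(C/C_1)\,\eta\,e^{-\beta_0k_i/2}.
\end{equation}
The operator $dF(\bw)-\bL$ is block diagonal, so its trace norm is at most $C\sum H_i|w_i|\le(C/C_1)\eta$.

For large $C_1$, the map $\bw\mapsto\bw-\bL^{-1}(F(\bw)-(0,y))$ is thus a contraction of the ball. Its fixed point depends smoothly on $y$ and defines $\sigma^y$. Property (b) follows from \eqref{e:decay}. So does (a), because the total time shift is at most $C\sum H_i|w_i|$. The vector $w_0$ determines $\bw$, and hence $y$. Finally $|\det dF(\bw)|=D_B(\sigma^y)$, so the trace norm bound gives (c).
\end{proof}

\subsection{Counting}

For a set $\cF$ of arcs define
\[
W(\cF)=\sum_{\text{classes }\mathfrak c\text{ meeting }\cF}\ \sup_{\sigma\in\mathfrak c\cap\cF}\Lambda(\sigma)^{-1}.
\]
We use the same definition for sets of pairs. The class of a pair is the pair of classes, and its $\Lambda$ is the product. The function $W$ is monotone and subadditive. By (E2) and Lemma \ref{l:jac}(a), the set of concatenations of arcs of $\cF_0$ with arcs of $\cF_1$ satisfies
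\begin{equation}\label{e:sub}
W(\cF_0\cF_1)\le C\,W(\cF_0)W(\cF_1).
\end{equation}
The same bound holds when an arc is cut into three pieces and two of them are grouped into a pair.

Let $\cA_k$ be the set of arcs with length in $[k,k+1)$. For $|u|\le u_0$ and $j\geq1$, let $\cY_j(u)$ be the set of pairs with jump $u$ and both lengths in $[2j,2j+1]$, such that $\Delta_0\le e^{-\alpha j}$ at some time within $j$ of the junction.

\begin{lemm}\label{l:vol}
The $(\theta,\kappa)$-good elements of $\cA_k$ have $W\le C\kappa^{-AN}$. The $(\theta,\kappa)$-good elements of $\cY_j(u)$ have $W\le C\kappa^{-AN}je^{-\alpha j}$.
\end{lemm}

\begin{proof}
Choose at most one such element $\sigma$ in each class. Apply Lemma \ref{l:cont} with $B_{\rm o}$, and let $V(\sigma)$ be the set of initial points of the last piece of $\sigma^y$, for $\eta\le r_0/2$. Poincar\'e maps are injective and preserve $dz$, and $D_{B_{\rm o}}(\sigma)\le\Lambda(\sigma)$. So $V(\sigma)$ has measure at least $c\kappa^{AN}/\Lambda(\sigma)$.

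The sets $V(\sigma)$ have bounded overlap. Indeed, let $z\in V(\sigma)$. The last piece of $\sigma^y$ follows the forward $\theta$-trajectory of $z$. For a pair, the first piece follows the backward $\theta$-trajectory of $z+u$. Each piece stops on a section at a time in a fixed interval of bounded length. So there are boundedly many possibilities for $\sigma^y$. Two elements with the same $\sigma^y$ and the same end cells are equivalent. Hence
\[
\sum_\sigma\Lambda(\sigma)^{-1}\le C\kappa^{-AN}\Big|\bigcup_\sigma V(\sigma)\Big|,
\]
which gives the first bound.

For the second, let $Y$ be the set of points of the sections whose $\theta$-trajectory meets $\{\Delta_0\le\delta\}$ at a time $|t|\le2j+2$. Such a trajectory spends time at least $\delta$ in $\{\Delta_0\le C\delta\}$, a set of volume $O(\delta^2)$. Invariance of volume gives $|Y|\le Cj\delta$. By Lemma \ref{l:cont}(b), $V(\sigma)\subset Y\cup(Y-u)$ for $\delta=Ce^{-\alpha j}$.
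\end{proof}

With $\theta=0$, the bound on $|Y|$ also shows that almost no point of a section lies on a grazing trajectory.

\begin{prop}\label{p:count}
There are $C,\beta_1>0$ such that $W(\cA_k)\le C$ for all $k$. Moreover, let $|u|\le u_0$ and let $0\le L\le k/10$ be an integer. Then the returns $\sigma\in\cA_k$ with $u_\sigma=u$ that are not $(0,e^{-\alpha L})$-good have $W\le Ce^{-\beta_1L}$.
\end{prop}

\begin{proof}
Put $Z_k=\max(1,W(\cA_0),\dots,W(\cA_k))$. By (E1) and \eqref{e:sub}, $Z_k\le C^{k+1}$. So $p=\limsup k^{-1}\log Z_k$ is finite.

\smallskip\noindent\textbf{Step 1:} $p=0$.
An arc with an angle below $2\theta$ can be cut into at most three arcs so that this reflection lies on one of length at most $4T_0+4$. By (E1), Lemma \ref{l:jac}(c) and \eqref{e:sub},
\begin{equation}\label{e:small}
W(\{\sigma\in\cA_k\text{ with an angle below }2\theta\})\le C\theta^{1/2}\sum_{i+j\le k}Z_iZ_j .
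\end{equation}
By \eqref{e:clear} and Lemma \ref{l:vol}, the other arcs of $\cA_k$ have $W\le C\theta^{-2AN}$. Taking $\theta=e^{-\delta k}$ gives $p\le\max(p-\delta/2,\,2AN\delta)$ for every $\delta>0$. Hence $p=0$.

\smallskip\noindent\textbf{Step 2:} $W(\cY_j(u))\le Ce^{-3\beta_1j}$ for some $\beta_1>0$.
Take $\theta=e^{-\delta j}$ with $2AN\delta=\alpha/2$. By \eqref{e:small} and Step 1, the pairs with an angle below $2\theta$ contribute at most $Ce^{-\delta j/4}$. By \eqref{e:clear} and Lemma \ref{l:vol}, the others contribute at most $Cje^{-\alpha j/2}$.

\smallskip\noindent\textbf{Step 3:} $Z_k$ is bounded.
Let $L\ge10(T_0+3)$ be an integer. Let $\mathcal B_{k,L}$ be the set of $\sigma\in\cA_k$ such that $\Delta_0(\sigma(t))<e^{-\alpha\langle t\rangle}$ for some $t$ with $\langle t\rangle\ge L$. For such an arc put $j=\lceil\langle t\rangle/3\rceil$. Starting from the end nearer to $t$, cut off two consecutive arcs with lengths in $[2j,2j+1]$. They form an element of $\cY_j(0)$. What remains is an arc with length in $[k-4j-2,k-4j+1)$. Therefore
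\begin{equation}\label{e:bad}
W(\mathcal B_{k,L})\le CZ_k\sum_{j\ge L/3}e^{-3\beta_1j}\le C_3e^{-\beta_1L}Z_k .
\end{equation}

Now let $k\ge10L$ and $\sigma\in\cA_k\setminus\mathcal B_{k,L}$. Remove from each end an arc with length in $[L,L+1]$. The middle arc is $(0,e^{-\alpha(L+1)})$-good. By (E1), \eqref{e:sub} and Lemma \ref{l:vol}, $W(\cA_k\setminus\mathcal B_{k,L})\le C(L)$. Fix $L$ with $C_3e^{-\beta_1L}\le\frac12$. Then $Z_k\le\max(Z_{10L},\,C(L)+Z_k/2)$, so $Z_k$ is bounded.

\smallskip\noindent\textbf{Step 4:} Returns.
By Step 3 we may assume $L\ge10(T_0+3)$. If $\sigma$ is not $(0,e^{-\alpha L})$-good, then either $\sigma\in\mathcal B_{k,L}$, or $\Delta_0<e^{-\alpha L}$ within time $L$ of an end. In the second case, cut off a final arc and an initial arc with lengths in $[2L,2L+1]$. In this order they form an element of $\cY_L(u)$. The bound now follows from \eqref{e:bad} and Steps 2 and 3.
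\end{proof}

\section{Regularized flat trace}\label{s:trace}

Let $dx$ be the volume of $h$. Following \cite{K26}, $E_\eps$ is the operator on $M$ with kernel
\[
k_\eps(x,x')=\eps^{-N-1}\chi\big(d(x,x')/\eps\big)\,(1-\chi_1)\big(d(x',\partial M)/4\eps\big).
\]
Here $\chi,\chi_1\in C_c^\infty([0,1))$ are nonnegative, $\int_{\R^{N+1}}\chi(|V|)\,dV=1$, $\chi_1\le1$, and $\chi_1=1$ on $[0,\frac12]$. Since $E_\eps$ is Hilbert--Schmidt,
\[
\Tr_\eps(t)=\int_MG_\eps(\varphi^tx,x)\,dx,\qquad G_\eps(x'',x)=\int_Mk_\eps(x'',x')k_\eps(x',x)\,dx' .
\]
We have $0\le G_\eps\le C\eps^{-N-1}$. The kernel $G_\eps$ vanishes unless its arguments are within $2\eps$ of each other and at least $\eps$ away from $\partial M$. Put $\Theta(|\cdot|)=\chi(|\cdot|)*\chi(|\cdot|)$ on $\R^{N+1}$. In any chart,
\begin{equation}\label{e:kernel}
G_\eps(x+\eps V,x)=\eps^{-N-1}\big(\Theta(|V|_{h(x)})+O(\eps)\big)\qquad\text{if }d(x,\partial M)\ge5\eps .
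\end{equation}

For a patch $(S,\rho)$, using the chart $(s,z)$, define
\begin{align*}
I_\eps(f,\rho)&=\iint f(t)\rho(x)G_\eps(\varphi^tx,x)\,dx\,dt,\\
\psi(z,u)&=\iint\rho(e^{sX}z)\,\Theta\big(|(\tau,u)|_{h(s,z)}\big)\sqrt{\det h(s,z)}\,d\tau\,ds .
\end{align*}
Then $\psi\ge0$ has compact support, and $\int\psi(z,u)\,du=\int\rho(e^{sX}z)\,ds$.

\begin{lemm}\label{l:red}
The function $\psi$ is H\"older continuous with exponent $\frac12$. For $f\in C_c^1((t_0,\infty))$ and small $\eps$,
\[
I_\eps(f,\rho)=\eps^{-N}\int\sum_{\sigma:\,z_\sigma=z}\Big(f(T_\sigma)\psi(z,u_\sigma/\eps)+O\big(\eps^{1/2}\|f\|_{C^1}\big)\Big)\,dz .
\]
Here $z$ ranges over the projection of $\supp\rho$ to $S$, and $\sigma$ over the returns to $S$ with $|u_\sigma|\le C_0\eps$ and $\operatorname{dist}(T_\sigma,\supp f)\le C_0\eps$. The constants depend only on the patch and on $t_0>0$.
\end{lemm}

\begin{proof}
Suppose $\rho(x)G_\eps(x'',x)\ne0$. Write $x=e^{sX}z$ and $x''=e^{(s+\eps\tau)X}(z+\eps u)$, with $|(\tau,u)|\le C_0$. The orbit segment joining $x''$ to $S$ lies in $M^\circ$. This is clear for an interior patch. For a boundary patch it follows from \eqref{e:escape}, since $b(x'')\ge c\eps$ and $\pm Xb(x'')\ge-C\eps$. So $x''=\varphi^tx$ if and only if there is a return from $z$ to $z+\eps u$ of length $t-\eps\tau$. We substitute $t=T_\sigma+\eps\tau$ and use \eqref{e:kernel}.

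It remains to treat the points near $\partial\Omega$. Near a boundary point either $|Xb|\ge c$ or $X^2b\ge c$. So for each $z$, the set of $s$ for which $e^{sX}z\in\supp\tilde\rho$ is within $\delta$ of $\partial\Omega$ has measure $O(\delta^{1/2})$. This bounds the contribution of the points where \eqref{e:kernel} does not apply. It also gives the H\"older continuity.
\end{proof}

\begin{lemm}\label{l:local}
Let $(S,\rho)$ be a patch whose section is centred at a point $x_0$ of a non-degenerate closed trajectory $\gamma$. If $\supp\rho$ is small enough and $\supp f$ is close enough to $T_\gamma$, then
\[
I_\eps(f,\rho)=\frac{f(T_\gamma)}{|\det(I-\cP_\gamma)|}\int\rho(e^{sX}x_0)\,\omega_\gamma(e^{sX}x_0)\,ds+O\big(\eps^{1/2}\|f\|_{C^1}\big).
\]
\end{lemm}

\begin{proof}
The only possible return in Lemma \ref{l:red} goes from $z$ to $P(z)$. If it occurs in the sum, then $|z|+|a(z)|\le C\eps$ by Lemma \ref{l:close}. So we put $z=\eps w$, with $w$ in a large fixed ball. We discard the slabs $|\ell_j(w,0)|\le C'\eps$, with $C'$ large; they have measure $O(\eps)$.

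Let $w$ lie outside the slabs. If $w\in\cC_{x_0}$, then Lemma \ref{l:lin} gives $a=0$, $T(z)=T_\gamma+O(\eps)$, and $(P(z)-z)/\eps=(\cP_{x_0}-I)w+O(\eps)$. Conversely, suppose the return occurs in the sum. If $j$ were the first index with $a_j>0$, then \eqref{e:lin} would give $|\ell_j(z,0)|\le C\eps^2$, which is excluded. So $a=0$, and \eqref{e:lin} gives $w\in\cC_{x_0}$. Therefore
\[
I_\eps(f,\rho)=f(T_\gamma)\int_{\cC_{x_0}}\psi\big(0,(\cP_{x_0}-I)w\big)\,dw+O\big(\eps^{1/2}\|f\|_{C^1}\big).
\]
Substitute $u=(\cP_{x_0}-I)w$. The function $\Theta(|\cdot|_h)\sqrt{\det h}$ is a probability density invariant under $h$-rotations. So its integral over the cone $\R\times(\cP_{x_0}-I)\cC_{x_0}$ is $\omega_\gamma(e^{sX}x_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Fix $\bar x\in M$, an admissible sign, and $\bar t\in\mathcal I$. Let $x_0=e^{\pm s_0X}\bar x$, and take $\rho$ and $f$ supported near $\bar x$ and $\bar t$. Suppose $\varphi^{\bar t}x_0\ne x_0$. Since limits of returns are returns, $I_\eps(f,\rho)=0$ for small $\eps$, and no closed trajectory with period in $\supp f$ meets $\{\rho\neq0\}$. If $\varphi^{\bar t}x_0=x_0$, then Lemma \ref{l:local} applies, and by Lemma \ref{l:close} the point $0$ is an isolated fixed point of $P$. Compactness of $M\times\mathcal I$ and a partition of unity give the theorem.
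\end{proof}

\begin{rema}\label{r:nec}
Let $m=1$, and suppose that (i) holds in Definition \ref{d:nondeg} but (ii) fails. Then the conclusion of Lemma \ref{l:local} fails too. Indeed, there is $w_0\in\ker\ell_1$ with $\cL(w_0,1)=w_0$. The reflected trajectories are smoothly parametrized by $(w,a)$ with $w\in\ker\ell_1$ and $a>0$. In these coordinates $dz\asymp a\,dw\,da$ and $P(z)-z=\cL(w,a)-w+O(|w|^2+a^2)$. The set $\{a<c\sqrt\eps,\ |w-aw_0|<c\eps\}$ has measure comparable to $\eps^N$, and $|P(z)-z|\le Cc\eps$ on it. Since $\Theta(0)>0$, it adds a positive amount to the contribution of the unreflected trajectories.
\end{rema}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:curv}, Theorem \ref{t:local} applies on every compact interval. So let $T\ge T_0+2$, and let $f$ be supported in $[T,T+1]$ with $\|f\|_{C^1}\le1$. Let $(S,\rho)$ be one of the patches of \S\ref{s:long}. For $|u|\le u_0$ and $|u'|\le C_0$ put
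\[
\Xi(u,u')=\sum_{\sigma:\,u_\sigma=u}\frac{f(T_\sigma)\psi(z_\sigma,u')}{|\det(I-\cP_\sigma)|},
\]
where the sum is over arcs that are returns to $S$. These arcs are pairwise inequivalent by (E3). So Lemma \ref{l:jac}(b) and Proposition \ref{p:count} give
\begin{equation}\label{e:sum}
\sum_{u_\sigma=u,\ |T_\sigma-T|\le2}|\det(I-\cP_\sigma)|^{-1}\le C .
\end{equation}
Almost every return in Lemma \ref{l:red} is an arc, and locally the map $z_\sigma\mapsto u_\sigma$ has Jacobian $|\det(I-\cP_\sigma)|$. The area formula and \eqref{e:sum} give
\begin{equation}\label{e:area}
I_\eps(f,\rho)=\int_{|u'|\le C_0}\Xi(\eps u',u')\,du'+O(\eps^{1/2}).
\end{equation}

We claim that for some $\beta\in(0,\frac12]$ and all $|u_1|,|u_2|\le C_0\eps$,
\begin{equation}\label{e:holder}
|\Xi(u_1,u')-\Xi(u_2,u')|\le C(\eps^\beta+e^{-\beta T}).
\end{equation}
Only the Lipschitz norm of $f$ will be used, so we may assume $f\ge0$. Let $L$ be the integer part of $\min\big(T/10,\,|\log\eps|/(2A\alpha)\big)$. By Proposition \ref{p:count}, the arcs that are not $(0,e^{-\alpha L})$-good contribute $O(e^{-\beta_1L})$ to $\Xi(u_1,u')$.

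To every other arc with a nonzero term, apply Lemma \ref{l:cont} with $B_{\rm c}$ and $y=u_2-u_1$. Then $\eta\le C\eps^{1/2}$, and for small $\eps$ the trajectory $\sigma^y$ is an arc with $u_{\sigma^y}=u_2$. The map $\sigma\mapsto\sigma^y$ is injective by (E3). Parts (a) and (c) of that lemma, the H\"older continuity of $\psi$, and \eqref{e:sum} give
\[
\Xi(u_1,u')\le\Xi(u_2,u')+C\eps^{1/4}+Ce^{-\beta_1L}.
\]
Exchanging $u_1$ and $u_2$ proves \eqref{e:holder}.

The arcs with $u_\sigma=0$ are the closed trajectories without grazing points, with a marked point on the section. So $\int\Xi(0,u')\,du'$, summed over the patches, equals $\int f\,d\mu_0$. By \eqref{e:sum} this is $O(1)$, and \eqref{e:area} and \eqref{e:holder} give
\[
\int f(t)\Tr_\eps(t)\,dt=\int f\,d\mu_0+O(\eps^\beta+e^{-\beta T}).
\]
Letting $\eps\to0$ and using Theorem \ref{t:local}, we get $\int f\,d(\mu-\mu_0)=O(e^{-\beta T})$. This proves \eqref{e:uniform}.

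The measures $\mu_0$, $\mu-\mu_0$ and $\Tr_\eps(t)\,dt$ are nonnegative. So the stated bounds on $[T,T+1]$ follow, as does $\int_T^{T+1}\Tr_\eps(t)\,dt\le C$. On functions vanishing on $[0,t_0]$, both $\mu$ and $\Tr_\eps$ are therefore bounded for the norm $\sum_k\sup_{[k,k+1]}|f|$, uniformly for small $\eps$. Compactly supported $C^1$ functions are dense for this norm, so Theorem \ref{t:local} gives \eqref{e:main}.
\end{proof}

\begin{rema}\label{r:sharp}
There are at least $c\eps^{-N-1}$ disjoint balls $U\subset M^\circ$ of radius $c\eps$ with $G_\eps\ge c\eps^{-N-1}$ on $U\times U$. By the mean ergodic theorem, the time average of $\mathfrak m(U\cap\varphi^{-t}U)$ is at least $\mathfrak m(U)^2$. Hence $\liminf T^{-1}\int_1^T\Tr_\eps(t)\,dt\ge c$, with $c$ independent of $\eps$. With Theorem \ref{t:main} this gives $\mu((0,T])\asymp T$ for large $T$. So both sides of \eqref{e:main} are infinite if $f(t)=1/t$ for large $t$.
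\end{rema}

\begin{proof}[Proof of Theorem \ref{t:zeta}]
Write $dx=\varrho\,d\mathfrak m$. Apply \eqref{e:mix} to $F_1=k_\eps(\cdot,x')$ and $F_2=\varrho\,k_\eps(x',\cdot)$, whose Lipschitz norms are $O(\eps^{-N-2})$. The product of their means is bounded, and equals $\varrho(x')^{-1}+O(\eps)$ when $d(x',\partial M)\ge5\eps$. Integrating in $x'$ gives
\[
\Tr_\eps(t)=1+O\big(\eps+\eps^{-2N-4}e^{-ct}\big).
\]
Take $\eps=\eps_0e^{-cT/(2N+5)}$ in \eqref{e:uniform}. For some $\delta>0$, and all $T\geq1$ and $f\in C^1$ supported in $[T,T+1]$, we get
\begin{equation}\label{e:equi}
\Big|\int f\,d\mu-\int f\,dt\Big|\le C\|f\|_{C^1}e^{-2\delta T}.
\end{equation}
By Theorem \ref{t:main} the same holds for $\mu_0$, so the rest of the proof applies to both measures.

Take a smooth partition of unity consisting of the translates by $\frac12\mathbb Z$ of a function supported in $[0,1]$. The periods $T_\gamma$ are bounded away from zero. Decomposing $e^{-\lambda t}$ and using \eqref{e:equi}, we see that
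\[
\frac{\zeta_0'(\lambda)}{\zeta_0(\lambda)}-\frac1\lambda=\int_0^\infty e^{-\lambda t}\,(d\mu-dt)
\]
extends holomorphically to $\operatorname{Re}\lambda>-2\delta$. So $\zeta_0(\lambda)/\lambda$ is the exponential of a holomorphic function there.

For the asymptotics, bound $1_{(-\infty,T]}$ from above and below by smooth step functions with transitions of width $e^{-\delta T}$, and decompose them in the same way. By \eqref{e:equi}, their integrals over $(0,\infty)$ against $d\mu-dt$ equal a constant $c_0$ up to $O(e^{-\delta T})$.
\end{proof}

\section{Weights for multiple glancing points}\label{s:weights}

For $m\le1$ the weight $\omega_\gamma$ does not depend on $h$. We show that this fails as soon as there are two grazing points.

\begin{prop}\label{p:weight}
Assume \eqref{H}, and let $\gamma$ have $m\ge2$ grazing times in one period. Let $\vartheta$ be the proportion of times $s$ for which $\cC_{\varphi^sx}\ne\emptyset$, where $x\in\gamma$. If $m=2$, then $\vartheta=1$. If $\vartheta=0$, then $\omega_\gamma=0$. If $\vartheta>0$, the values of $\omega_\gamma$ as $h$ varies fill exactly the interval $(0,\vartheta/2)$, and the measure $\mu$ depends on $h$.
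\end{prop}

\begin{proof}
At an interior point $x$ of $\gamma$, regard $\xi_j=\ell_j((\cP_x-I)^{-1}\cdot,0)$ as a covector on $T_xM$. Let $U$ be a centred Gaussian vector in $T_xM$ with covariance $h^{-1}$. Then $\omega_\gamma(x)$ is the probability that $\xi_j(U)>0$ for all $j$. It is positive exactly when $\cC_x\ne\emptyset$.

By \eqref{e:Q1} and \eqref{e:Q2}, a Jacobi field vanishing at $t_1$ and $t_2$ is zero. So $w\mapsto(J_w(t_1),J_w(t_2))$ is an isomorphism, and $\xi_1,\xi_2$ are linearly independent. Hence
\[
\omega_\gamma(x)\le\frac12-\frac{\angle_h(\xi_1,\xi_2)}{2\pi}\in\Big(0,\frac12\Big),
\]
with equality if $m=2$. This proves the first two assertions, and shows that $0<\omega_\gamma<\vartheta/2$ when $\vartheta>0$.

Now replace $h^{-1}$ by $h^{-1}+R^2\,Y\otimes Y$, where $Y$ is a smooth vector field. This adds to $U$ an independent Gaussian multiple of $RY$. As $R\to\infty$, $\omega_\gamma(x)$ tends to $\frac12$ where all $\xi_j(Y)>0$, and to $0$ where $\xi_1(Y)>0>\xi_2(Y)$. Either condition can be arranged on any compact part of $\{x\in\gamma\cap M^\circ:\cC_x\ne\emptyset\}$. So $\omega_\gamma$ comes arbitrarily close to $\vartheta/2$ and to $0$. By continuity in $R$ it takes all values in between. Finally, $Y$ can be supported away from the finitely many other closed trajectories of period $T_\gamma$, so $\mu(\{T_\gamma\})$ changes with $h$.
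\end{proof}

The case $m=2$ occurs for the second iterate of any trajectory that grazes once. It also occurs in a Sinai billiard when a trajectory bouncing between two scatterers is tangent to exactly one other. For such tables the flat trace exists for every $h$, but it is not determined by the flow alone. By Theorem \ref{t:main}, the part of it that depends on $h$ decays exponentially in time.

\end{document}
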